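\documentclass[twocolumn,amsmath,amssymb,aps,pra,nofootinbib]{revtex4-2}
\usepackage{bm}
\usepackage{hyperref}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Exact long-time state of a dissipative impurity with spin-orbit coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An impurity with spin-orbit coupling (SOC) in a Caldeira-Leggett bath has been predicted to form steady spin domains. The prediction rests on a one-dimensional Born-Markov master equation. Here, we derive the long-time state of the impurity from the Hamiltonian without approximations. The result holds in any dimension, for any number of spin states, at any positive temperature, and for any strength of damping, SOC and Zeeman field. The harmonic trap may have a smooth bounded distortion of any size. We prove that the impurity remembers only finitely many spin-helix amplitudes, which we list. Apart from these, it relaxes to the Gibbs state of the coupled system. For spin $1/2$, memory survives if and only if all spin-orbit fields and the Zeeman field are parallel, and in that case we obtain the exact profile of the domains. As a byproduct, we prove return to equilibrium for a particle in a double well and for the spin-boson model, with no smallness condition on the anharmonicity, the tunneling amplitude or the coupling to the bath.
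\end{abstract}

\maketitle

A particle that moves through a medium forgets its initial position and momentum. Whether it also forgets its spin is less clear when the medium acts only on the position, so that the spin feels the bath only through spin-orbit coupling (SOC). The question matters for spin lifetimes in semiconductors~\cite{Schliemann,Bernevig,Westfahl} and for cold atoms with laser-induced SOC~\cite{Galitski}. Ghazaryan, Cappellaro, Lemeshko and Volosniev~\cite{Ghazaryan} addressed it by adding SOC to the Caldeira-Leggett master equation~\cite{CL}. They showed that in one dimension (1D) the SOC can be gauged out of this equation, and that a quench then produces steady spin domains. With a transverse magnetic field, they solved the equation to first order in the SOC and found undamped precession. Their analysis uses the Born, Markov and high-temperature approximations. It leaves open the final state whenever the SOC cannot be gauged out, which is the generic situation in two and three dimensions.

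In this work, we find the final state for the full impurity-bath Hamiltonian. First, we state the general result: the impurity keeps the amplitudes of a finite set of spin helices, determined by the commutators of the SOC and Zeeman matrices, and everything else thermalizes. The proof compares the bath waves that approach the impurity with those that leave it, and needs no small parameter. Next, we discuss systems without SOC, where the result already goes beyond the known theorems on thermalization. Finally, we turn to systems with SOC. We show that the 1D domains of Ref.~\cite{Ghazaryan} persist at any damping and temperature, and that any transverse field or any non-Abelian SOC erases them.

\textit{The impurity-bath Hamiltonian}.
We consider an impurity with $N$ internal states in $d$ dimensions, and set $\hbar$ and all masses to one:
\begin{align}
H_{\rm tot}={}&\frac12\sum_{j=1}^d\Pi_j^2+A_0+\frac{\omega_0^2\mathbf q^2}{2}+U(\mathbf q)\nonumber\\
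&+\frac12\sum_n\Big[\bm\pi_n^2+\omega_n^2\Big(\mathbf x_n-\frac{c_n\mathbf q}{\omega_n^2}\Big)^2\Big],
\label{eq:H}
\end{align}
where $\Pi_j=p_j+A_j$. Here $A_0,\dots,A_d$ are arbitrary constant Hermitian $N\times N$ matrices. A linear SOC $\sum_jA_jp_j$ with a Zeeman term $H_Z$ corresponds to $A_0=H_Z-\frac12\sum_jA_j^2$. The trap frequency $\omega_0$ is positive. The real function $U$ is continuously differentiable, and $U$ and $\nabla U$ are bounded. It need not be small, so it can describe an optical lattice or a high barrier.

The bath has a continuous spectral function $J(\omega)$, the limit of $\sum_nc_n^2\delta(\omega-\omega_n)/(2\omega_n)$. It enters through the response function of the damped oscillator,
\begin{align}
\tilde\chi(z)&=\int_0^\infty dt\,\chi(t)e^{izt}\nonumber\\
&=\Big[\omega_0^2-z^2-z^2\int_0^\infty\frac{2J(\omega)\,d\omega}{\omega(\omega^2-z^2)}\Big]^{-1},
\label{eq:chi}
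\end{align}
where $\im z>0$. We extend $\chi(t)$ to an odd function and assume that

(i) $J(\omega)>0$ for $\omega>0$, and $\int_0^\infty d\omega\,J(\omega)/\omega<\infty$;

(ii) $\chi$ and $\dot\chi$ are integrable, and $\im\tilde\chi(\omega)>0$ for $\omega>0$.

\noindent The Ohmic bath of Ref.~\cite{Ghazaryan}, $J=(2\gamma/\pi)\omega\Omega_c^2/(\Omega_c^2+\omega^2)$, satisfies both conditions for all $\gamma,\Omega_c>0$. Indeed, for this bath
\begin{equation}
\tilde\chi(z)^{-1}=\omega_0^2-z^2-\frac{2i\gamma\Omega_cz}{\Omega_c-iz},
\label{eq:drude}
\end{equation}
so that $\im\tilde\chi=\pi J|\tilde\chi|^2$. In the variable $s=-iz$, the poles solve $s^3+\Omega_cs^2+(\omega_0^2+2\gamma\Omega_c)s+\Omega_c\omega_0^2=0$. They have negative real parts by the Routh-Hurwitz criterion, so $\chi$ and $\dot\chi$ decay exponentially.

Let us recall what is known about such models. With SOC, the Caldeira-Leggett model has also been treated by quasiclassical~\cite{Hata} and variational~\cite{Sinha} methods, and by viewing the damped orbital motion as an effective bath for the spin~\cite{Westfahl}. A pure-gauge SOC is known to conserve a spin helix~\cite{Schliemann,Bernevig,Chen,Tokatly}. Proofs that a finite-level system returns to equilibrium in a bosonic bath require weak coupling~\cite{JP96,BFS,DJ,FM}; see Refs.~\cite{Trushechkin,Miniatures} for reviews. For the spin-boson model, K\"onenberg, Merkli and Song~\cite{KMS} allow any coupling but require a small tunneling amplitude. For an anharmonic oscillator, the question goes back to Benguria and Kac~\cite{BK}. The available proofs sum a Dyson series~\cite{Maassen,FL,MB}, and Maassen and Botvich~\cite{MB} point out that this method does not reach non-convex potentials. Results without a small parameter exist for classical particles~\cite{JP98}. We are not aware of such a result for the quantum model~\eqref{eq:H}, except when it reduces to a quadratic Hamiltonian.

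\textit{Long-time state of the impurity}.
Let $\mathfrak g$ be the real Lie algebra generated by $A_0,\dots,A_d$ under the bracket $i[\cdot,\cdot]$. Let $\mathfrak s\subset\mathfrak g$ be spanned by the nested commutators
\begin{equation}
i[A_\mu,A_\nu],\quad i[A_\lambda,i[A_\mu,A_\nu]],\quad\dots,
\label{eq:s}
\end{equation}
where the indices run from $0$ to $d$. These are the field strengths of the gauge potential $A_\mu$ and their covariant derivatives. We write $A_\mu=a_\mu+S_\mu$, with $S_\mu\in\mathfrak s$ and $a_\mu$ orthogonal to $\mathfrak s$ in the trace inner product. The matrices $a_\mu$ commute with all of $\mathfrak g$, because $\Tr([a_\mu,x]y)=\Tr(a_\mu[x,y])=0$ for $x,y\in\mathfrak g$. The $a_j$ form the part of the SOC that can be gauged out. We define
\begin{align}
\cC&=\{C\in\mathbb C^{N\times N}:\ [C,\mathfrak s]=0\},\nonumber\\
\hat C&=GCG^\dagger,\qquad G=e^{-i\sum_ja_jq_j},
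\label{eq:C}
\end{align}
and call the operators $\hat C$ with $C\in\cC$ spin helices. They are not damped:
\begin{equation}
\hat C(t)=e^{ia_0t}\,\hat C\,e^{-ia_0t}.
\label{eq:helix}
\end{equation}

Our main result is that nothing else survives. Let $\rho_S(t)$ be the reduced density matrix of the impurity. Let $\rho_\beta$ be the reduction of the Gibbs state of $H_{\rm tot}$ at inverse temperature $\beta$, often called the mean-force Gibbs state~\cite{Trushechkin}. The initial state can be any normal state, i.e., any density matrix in the thermal representation of the infinite system (see Appendix~\ref{app:A}). This class contains correlated states. It also contains $\rho_S(0)\otimes\rho_B^{\rm eq}$, where $\rho_S(0)$ is arbitrary and $\rho_B^{\rm eq}$ is the thermal state of the free bath.

\textbf{Theorem.} \emph{Assume (i), (ii) and $0<\beta<\infty$. For every normal initial state,}
\begin{equation}
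\lim_{t\to\infty}\big\|\rho_S(t)-\rho_\beta\hat D_t\big\|_1=0,
\label{eq:main}
\end{equation}
\emph{where $\|\cdot\|_1$ is the trace norm and $D_t\in\cC$ is the unique solution of the finite linear system}
\begin{equation}
\Tr[\rho_\beta\hat D_t\hat C]=\Tr[\rho_S(0)e^{ia_0t}\hat Ce^{-ia_0t}],\quad C\in\cC.
\label{eq:D}
\end{equation}
\emph{In particular, $\rho_S(t)\to\rho_\beta$ for all initial states if and only if $A_0,\dots,A_d$ have no common nontrivial invariant subspace.}

The proof is given in Appendix~\ref{app:B} and has three steps. First, an observable in the far future commutes with the waves that have already left the impurity, and an observable in the far past commutes with the waves that have yet to arrive. Second, an operator that commutes with both sets of waves commutes with their difference, which is the radiation emitted by the impurity. The bath absorbs at every nonzero frequency, so this radiation records the velocity $\Pi_j(t)$. We deduce that such an operator must be a spin helix. Third, we evolve an observable into the far future and then into the far past, taking a weak limit each time. At positive temperature the two operations commute. The result is therefore both a far-future and a far-past observable, and hence a helix.

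Incoming and outgoing fields are standard tools~\cite{YF,Robinson}, and so are weak limit points of the time evolution~\cite{Foguel}. The scattering proofs of Refs.~\cite{Maassen,FL,MB} show that the incoming fields generate all observables, which is where they need a small parameter. The argument above does not need this completeness property.

\textit{Relaxation without SOC}.
For $N=1$, the theorem says that a Caldeira-Leggett particle thermalizes in the potential $\omega_0^2\mathbf q^2/2+U$ for any size of $U$. This includes double wells with arbitrarily high barriers, and thus the metastable potentials that Ref.~\cite{MB} identifies as out of reach.

The same proof applies to the spin-boson model,
\begin{equation}
H_{\rm sb}=\frac{\epsilon}{2}\sigma_z+\frac{\Delta}{2}\sigma_x+\sigma_z\sum_nc_nx_n+H_B,
\label{eq:sb}
\end{equation}
where $H_B$ describes free oscillators. In Appendix~\ref{app:C}, we show that every normal state converges to the Gibbs state for all $\Delta\ne0$, all $\epsilon$ and all $0<\beta<\infty$. The admissible baths include $J=\lambda\omega^se^{-\omega/\Omega_c}$ with any $\lambda,s>0$. For these baths, the restriction to small $\Delta$ in the return-to-equilibrium theorem of Ref.~\cite{KMS} is unnecessary.

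\textit{Relaxation with SOC}.
For spin $1/2$, we write $A_\mu=\mathbf u_\mu\cdot\bm\sigma$ and drop a constant in $A_0$. There are only two cases. If all vectors $\mathbf u_0,\dots,\mathbf u_d$ are parallel, then $\mathfrak s=0$ and all three components of the helix survive. Otherwise, $\mathfrak s=\mathfrak{su}(2)$ and $\rho_S(t)\to\rho_\beta$.

We start with the 1D system of Ref.~\cite{Ghazaryan}, with coordinate $y$ and $A_1=\alpha\sigma_x$. We allow a parallel field, $A_0=h\sigma_x$. The spin densities $\bar\sigma_i(y,t)=\Tr_{\rm spin}[\sigma_i\rho_S(y,y,t)]$ then approach
\begin{equation}
\bar\sigma_z+i\bar\sigma_y\simeq n_\beta(y)\,e^{-2i(\alpha y+ht)}\big\langle(\sigma_z+i\sigma_y)e^{2i\alpha y}\big\rangle_{0}.
\label{eq:profile}
\end{equation}
Here $n_\beta$ is the equilibrium density without SOC, $\langle\cdot\rangle_0$ is the initial average, and the difference of the two sides vanishes in $L^1$ as $t\to\infty$. The quench of Ref.~\cite{Ghazaryan} starts from a spin-up packet with density proportional to $e^{-y^2/l_0^2}$. For $h=0$, its final state has\footnote{The appendix of Ref.~\cite{Ghazaryan} (arXiv version) has the opposite sign of $\alpha^2l_0^2$ in the exponent. This appears to be a misprint, since it gives $\langle\sigma_z\rangle>1$ at $t=0$.}
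\begin{equation}
\bar\sigma_y(y,\infty)=-e^{-\alpha^2l_0^2}\sin(2\alpha y)\,n_\beta(y).
\label{eq:domains}
\end{equation}
The local polarization $\bar\sigma_y/n_\beta$ is thus independent of the temperature, the bath and the trap. These affect only the envelope $n_\beta$. For $U=0$, the envelope is the known Gaussian~\cite{Grabert} with variance $\beta^{-1}\sum_{n\in\mathbb Z}\tilde\chi(i\nu_n)$, where $\nu_n=2\pi|n|/\beta$.

Next, we apply the transverse field studied in Ref.~\cite{Ghazaryan}, $A_0=h\sigma_y$ with $h=\mu_BB$. For any $\alpha h\neq0$, the impurity forgets its initial state. In a symmetric trap,
\begin{equation}
\bar\sigma_y(y,\infty)=\bar\sigma_y(-y,\infty),\quad\langle\sigma_x\rangle_\infty=\langle\sigma_z\rangle_\infty=0.
\label{eq:parity}
\end{equation}
The domains~\eqref{eq:domains}, which are odd in $y$, disappear. The precession $\langle\sigma_z\rangle\approx\cos2ht$ found at first order in $\alpha$, and the exchange of domains that comes with it, are therefore transients. Neither $\alpha\to0$ nor $h\to0$ commutes with $t\to\infty$.

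In two dimensions, Rashba and Dresselhaus couplings give $A_1=\alpha_D\sigma_x-\alpha_R\sigma_y$ and $A_2=\alpha_R\sigma_x-\alpha_D\sigma_y$, so that
\begin{equation}
[A_1,A_2]=2i(\alpha_R^2-\alpha_D^2)\sigma_z .
\end{equation}
At zero field, the condition $|\alpha_R|=|\alpha_D|$ of Refs.~\cite{Schliemann,Bernevig} is therefore necessary as well as sufficient for spin memory. If it fails, the spin density tends to zero, however strong the damping. Finally, consider a Raman-dressed atom of any spin $\mathbf F$, with $A_1=\alpha F_z$ and $A_0=hF_x+f(F_z)$. It thermalizes whenever $\alpha h\ne0$, because $F_z$ is nondegenerate and $F_x$ connects all neighboring levels.

\textit{Conclusions}.
We determined the long-time state of a trapped impurity with linear SOC in a Caldeira-Leggett bath. The helices~\eqref{eq:C} hold all the information that the impurity retains about its preparation. For spin $1/2$, the theorem gives two predictions for a quantum simulator of this model that need no knowledge of the bath parameters: the polarization profile~\eqref{eq:domains}, and its disappearance in a transverse field.

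The proof gives no relaxation rate, in contrast to weak-coupling results such as Ref.~\cite{JP96}. It also requires a trap, a positive temperature and a bath that absorbs at all frequencies. Rates at strong coupling, and baths of finite bandwidth, remain to be studied.

\onecolumngrid
\appendix

\section{Technical details for the definition of the model}
\label{app:A}

\subsection{Preliminaries}

We first diagonalize the quadratic part of $H_{\rm tot}$ (i.e., $A_\mu=U=0$) in the usual way~\cite{Ullersma}, one Cartesian direction at a time. Let $\kappa=(2J/\omega)^{1/2}$, which is in $L^2(0,\infty)$ by (i). Twice the potential energy is the closed quadratic form $\omega_0^2q^2+\int d\omega\,[\omega x(\omega)-\kappa(\omega)q]^2$ on $\mathbb R\oplus L^2(0,\infty)$. We call the associated positive operator $K$, and set $e=(1,0)$. For $\nu>0$, the equation $(K+\nu^2)(q,x)=(s,f)$ is solved by
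\begin{equation}
q=\tilde\chi(i\nu)\big(s+\langle w_\nu,f\rangle\big),\qquad x=\frac{f}{\omega^2+\nu^2}+w_\nu q,\qquad w_\nu=\frac{\omega\kappa}{\omega^2+\nu^2}.
\label{eq:resolvent}
\end{equation}
Hence $\tilde\chi(z)=\langle e,(K-z^2)^{-1}e\rangle$ and $\chi(t)=\langle e,K^{-1/2}\sin(K^{1/2}t)e\rangle$. By (ii), $\tilde\chi$ is continuous up to the real axis, so the spectral measure of $K^{1/2}$ in $e$ is $(2/\pi)\,\omega\im\tilde\chi(\omega)\,d\omega$. Its moments of order $-2$, $0$ and $2$ are $\omega_0^{-2}$, $1$ and $\omega_0^2+\|\kappa\|^2$. We shall use
\begin{equation}
\chi(0)=\chi(\pm\infty)=0,\qquad\dot\chi(0)=1,\qquad\int_0^\infty dt\,\chi(t)=\omega_0^{-2}.
\label{eq:chiprop}
\end{equation}
Since $\kappa>0$, the functions $w_\nu$ span a dense subspace of $L^2$, and $e$ is cyclic for $K$. All linear observables of the impurity and the bath are therefore limits of linear combinations of the positions $q^0_j(t)$. The superscript $0$ denotes evolution with the quadratic Hamiltonian.

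We represent the thermal state of this quadratic system following Refs.~\cite{AW,JP96}. The Hilbert space is $\mathbb C^N\otimes\mathbb C^N\otimes\mathcal F$, where $\mathcal F$ is the bosonic Fock space over $L^2(\mathbb R)\otimes\mathbb C^d$. Spin matrices act on the first factor. With the field operators $\phi_j(v)=b_j^\dagger(v)+b_j(v)$, we have
\begin{equation}
q_j^0(t)=\phi_j(e^{i\omega t}g),\qquad p_j=\phi_j(i\omega g),\qquad g(\omega)=\bigg[\frac{\im\tilde\chi(\omega)}{\pi(1-e^{-\beta\omega})}\bigg]^{1/2},\qquad
[q_j^0(s),q_k^0(u)]=-i\delta_{jk}\chi(s-u).
\label{eq:fock}
\end{equation}
The moments listed above show that $g$ and $\omega g$ are square integrable. The quadratic evolution is $\tau_t^0(Y)=e^{itL_0}Ye^{-itL_0}$, where $L_0=\sum_j\int_{\mathbb R}d\omega\,\omega\,b_j^\dagger(\omega)b_j(\omega)$. Let $\Psi_0$ be the product of a maximally entangled spin vector and the vacuum.

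The observables form the von Neumann algebra $\cM$ generated by the spin matrices and all $e^{i\lambda q_j^0(t)}$. The real span of the functions $e^{i\omega t}g$ is dense in the space of all $v\in L^2$ with $v(-\omega)=e^{-\beta\omega/2}\overline{v(\omega)}$. Indeed, if such a $v$ has $\operatorname{Re}\langle v,e^{i\omega t}g\rangle=0$ for all $t$, then $\bar vg(1+e^{-\beta\omega})=0$. Thus $\cM$ is the Araki-Woods algebra tensored with the spin matrices. It is a factor, i.e., its center is trivial. The vector $\Psi_0$ is cyclic and separating for $\cM$, and satisfies the Kubo-Martin-Schwinger (KMS) condition for $\tau^0$~\cite{AW,BR}. Normal states are those given by density matrices on this Hilbert space.

We use two properties of a cyclic and separating vector $\Psi$. First, $Y\Psi=0$ with $Y\in\cM$ implies $Y=0$. Second, a bounded family in $\cM$ converges strongly (weakly) if it does so on $\Psi$. Both hold because $\cM'\Psi$ is dense, where $\cM'$ is the commutant.

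Let $\cD$ be the set of vectors in the domain of $L_0$ with finitely many quanta. Let $R$ be a field operator plus a bounded self-adjoint operator. For bounded $X$, we understand $[X,R]$ as the form
\begin{equation}
\langle\psi',[X,R]\psi\rangle=\langle X^\dagger\psi',R\psi\rangle-\langle R\psi',X\psi\rangle,\qquad\psi,\psi'\in\cD.
\label{eq:form}
\end{equation}
It is additive in $R$. Since $\cD$ is a core for $R$, the form vanishes if and only if $X$ commutes with all $e^{i\lambda R}$. We then say that $X$ commutes with $R$.

\subsection{Initial conditions}

By the Stone-von Neumann theorem, $\mathbf q$, $\mathbf p$ and the spin matrices generate the algebra $\cM_S$ of all bounded operators on $L^2(\mathbb R^d)\otimes\mathbb C^N$. The fields
\begin{equation}
r_j(u)=q_j^0(u)-\dot\chi(u)q_j-\chi(u)p_j
\label{eq:r}
\end{equation}
commute with $\cM_S$, and together with $\cM_S$ they generate $\cM$. Hence $\cM=\cM_S\otimes\cM_B$, where the bath algebra $\cM_B$ is generated by the $r_j(u)$ and is a factor.

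We now check that the thermal state $\rho_B^{\rm eq}$ of the free bath is normal on $\cM_B$, so that product initial states are allowed. In the coupled quadratic system, positions have the covariance $\beta^{-1}\sum_n(K+\nu_n^2)^{-1}$ and momenta have the covariance $\beta^{-1}\sum_n[1-\nu_n^2(K+\nu_n^2)^{-1}]$. The symmetrized cross terms vanish. By Eq.~\eqref{eq:resolvent}, the variance of a bath observable $x(f)+\pi(f')$, with real $f,f'\in L^2$, differs from its free value by
\begin{equation}
\frac1\beta\sum_{n\in\mathbb Z}\tilde\chi(i\nu_n)\big[\langle w_{\nu_n},f\rangle^2-\nu_n^2\langle w_{\nu_n},f'\rangle^2\big].
\label{eq:covdiff}
\end{equation}
The free variance is at least $(\|f/\omega\|^2+\|f'\|^2)/\beta$. In the inner product defined by the free variance, the form~\eqref{eq:covdiff} therefore has trace norm at most
\begin{equation}
\sum_n\tilde\chi(i\nu_n)\big(\|\omega w_{\nu_n}\|^2+\nu_n^2\|w_{\nu_n}\|^2\big)\le\|\kappa\|^2\sum_n\frac1{\omega_0^2+\nu_n^2}<\infty.
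\end{equation}
The negative part of Eq.~\eqref{eq:covdiff} is bounded by a constant times $\|f'\|^2$, so the same observables have finite variance in both states. They include the $r_j(u)$.

The coupled variance is thus the identity plus a trace-class operator. It has no null vector, since by the uncertainty relation a null vector would commute with all bath observables. It is therefore bounded below, and the two variances define equivalent norms. The two-point functions differ by a trace-class operator, so their square roots differ by a Hilbert-Schmidt operator by the Powers-St\o rmer inequality~\cite{PS}. The Araki-Yamagami theorem~\cite{AY} states that two centered Gaussian states with these two properties are quasi-equivalent, i.e., they have the same normal states. Hence $\rho_S(0)\otimes\rho_B^{\rm eq}$ is normal on $\cM$.

\subsection{Time evolution and the Gibbs state}

The non-quadratic part of $H_{\rm tot}$ is
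\begin{equation}
Q=Q_1+Q_2,\qquad Q_1=\sum_jA_jp_j,\qquad Q_2=A_0+\frac12\sum_jA_j^2+U(\mathbf q),
\end{equation}
where $Q_2$ is bounded. The operator $L_0+Q_1$ is essentially self-adjoint on $\cD$, by Carleman's argument for Jacobi matrices. Suppose that $(L_0+Q_1)^\dagger\psi=\pm i\psi$, and let $\psi_n$ be the component with $n$ quanta. Each $\psi_n$ is in the domain of $L_0$. The operator $Q_1$ changes $n$ by one, with norm of order $\sqrt{n+1}$. We take the inner product with $\sum_{k\le n}\psi_k$ and keep the imaginary part:
\begin{equation}
\sum_{k\le n}\|\psi_k\|^2\le{\rm const}\,\sqrt{n+1}\,\|\psi_n\|\,\|\psi_{n+1}\|.
\end{equation}
Since $\sum_n\|\psi_n\|\|\psi_{n+1}\|$ converges and $\sum_n(n+1)^{-1/2}$ diverges, $\psi=0$. We denote the closure of $L_0+Q$ by $L$. The Heisenberg evolution generated by $H_{\rm tot}$ is $Y(t)=\tau_t(Y)=e^{itL}Ye^{-itL}$.

For the Gibbs state we use the following theorem of Derezi\'nski, Jak\v si\'c and Pillet~\cite{DJP}, in which $\mathcal J$ is the modular conjugation. Let $Q_1$ be self-adjoint and affiliated with $\cM$. Suppose that $L_0+Q_1$ and $L_0+Q_1-\mathcal JQ_1\mathcal J$ are essentially self-adjoint on the intersections of the domains of their terms, and that $\|e^{-\beta Q_1/2}\Psi_0\|<\infty$. Then the perturbed evolution preserves $\cM$, and $e^{-\beta(L_0+Q_1)/2}\Psi_0$ is a cyclic and separating KMS vector for it.

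Here $\mathcal JQ_1\mathcal J$ is also linear in the fields, so the argument above gives both self-adjointness conditions. The norm is finite because $\mathbf p$ is Gaussian in $\Psi_0$. We then apply the theorem a second time to add the bounded term $Q_2$, for which the hypotheses are automatic. This gives a normalized, cyclic and separating vector $\Psi_\beta$. The state $\langle Y\rangle_\beta=\langle\Psi_\beta,Y\Psi_\beta\rangle$ is the Gibbs (KMS) state of $H_{\rm tot}$. It is invariant under $\tau_t$, and its restriction to $\cM_S$ is $\rho_\beta$.

\subsection{Equations of motion}

Let $U_j=\partial_jU(\mathbf q)$. Our basic identity is the Yang-Feldman equation~\cite{YF}
\begin{equation}
\tau_t\big(q_j^0(u-t)\big)=q_j^0(u)+\int_0^tds\,\big[\dot\chi(s-u)A_j(s)+\chi(s-u)U_j(s)\big].
\label{eq:YF}
\end{equation}
To prove it, we set $\varphi=q_j^0(u)$ and $\Gamma_t=e^{itL}e^{-itL_0}$, so that the left side is $\Gamma_t\varphi\Gamma_t^\dagger$. We replace each $p_k$ in $Q$ by $\sin(\varepsilon p_k)/\varepsilon$. The resulting operator $Q_\varepsilon$ is bounded, and Eq.~\eqref{eq:fock} gives
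\begin{equation}
i[\tau_s^0(Q_\varepsilon),\varphi]=\tau_s^0\big(\dot\chi(s-u)A_j\cos\varepsilon p_j+\chi(s-u)U_j\big).
\end{equation}
This commutator is bounded too, so we can move $\varphi$ through the Dyson series of $\Gamma_t^\varepsilon$ term by term. On the domain of $\varphi$ we obtain
\begin{equation}
\varphi\,\Gamma_t^{\varepsilon\dagger}=\Gamma_t^{\varepsilon\dagger}(\varphi+I_\varepsilon),\qquad I_\varepsilon=\int_0^tds\,\tau_s^\varepsilon\big(\dot\chi(s-u)A_j\cos\varepsilon p_j+\chi(s-u)U_j\big).
\end{equation}
As $\varepsilon\to0$, $L_0+Q_\varepsilon$ converges to $L$ on the core $\cD$, so the unitary groups converge strongly. Then $I_\varepsilon$ converges strongly to the integral $I$ in Eq.~\eqref{eq:YF}. Since $\varphi$ is closed, $\Gamma_t\varphi\Gamma_t^\dagger$ extends $\varphi+I$. Both operators are self-adjoint, so they are equal.

We also need two derivatives at $t=0$. On vectors of $\cD$, and for any constant spin matrix $F$,
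\begin{equation}
\dot q_j=\Pi_j,\qquad\dot F=i[Q,F]=i[A_0,F]+\frac12\sum_k\big\{\Pi_k,i[A_k,F]\big\}.
\label{eq:deriv}
\end{equation}
The first follows from Eq.~\eqref{eq:YF} with $u=t$. The second holds because $F$ preserves $\cD$ and commutes with $L_0$.

\section{Technical details for the proof of the theorem}
\label{app:B}

\subsection{Spin helices are undamped}

This step is the gauge transformation of Refs.~\cite{Bernevig,Ghazaryan}, applied to the commuting part of the SOC. Let $Q'$ and $L'$ be obtained from $Q$ and $L$ by replacing $A_j$ with $S_j$ for $j\ge1$. Since $G$ commutes with $\mathfrak g$, we have $G^\dagger\Pi_jG=p_j+S_j$, and therefore $(\mathbf p^2/2+Q)G=G(\mathbf p^2/2+Q')$.

The operator $G$ is a finite sum of matrices times exponentials $e^{i\mathbf k\cdot\mathbf q}$. Differentiating $e^{i\mathbf k\cdot\mathbf q^0(t)}$ at $t=0$ shows that $[L_0,G]=[\mathbf p^2/2,G]$ as forms on $\cD$. Hence $LG=GL'$ as forms on the common core $\cD$, which implies
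\begin{equation}
e^{itL}=Ge^{itL'}G^\dagger.
\label{eq:gauge}
\end{equation}
Every $C\in\cC$ commutes with $L'-a_0$, and $a_0$ itself belongs to $\cC$. This proves Eq.~\eqref{eq:helix}.

\subsection{Incoming and outgoing fields}

By (ii), the integral in Eq.~\eqref{eq:YF} converges in operator norm as $t\to\pm\infty$. The limits are the outgoing ($+$) and incoming ($-$) fields,
\begin{equation}
q_j^\pm(u)=q_j^0(u)+\int_0^{\pm\infty}ds\,\big[\dot\chi(s-u)A_j(s)+\chi(s-u)U_j(s)\big],\qquad\tau_t\big(q_j^\pm(u)\big)=q_j^\pm(u+t).
\label{eq:inout}
\end{equation}
Let $\cZ$ be the set of $X\in\cM$ that commute with all $q_j^+(u)$ and all $q_j^-(u)$. It is invariant under $\tau_t$.

\textbf{Step 1.} \emph{If $Y\in\cM$ and $Y(t_n)\to X$ weakly along a sequence $t_n\to\pm\infty$, then $X$ commutes with all $q_j^\pm(u)$.}

Fix $\lambda$ and $j$, and let $W(u)=e^{i\lambda q_j^0(u)}$. We first show that
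\begin{equation}
[Y,W(u)]\to0\quad\text{strongly as }|u|\to\infty.
\label{eq:abelian}
\end{equation}
Let $Y_1$ be a finite sum of products of spin matrices and operators $e^{i\lambda'q_k^0(s)}$. Then $\|[Y_1,W(u)]\|\to0$, because $\chi$ vanishes at infinity. By Kaplansky's density theorem, $Y$ is a strong limit of such operators with $\|Y_1\|\le\|Y\|$. Given $\delta>0$, we choose $B\in\cM'$ with $\|W(0)\Psi_0-B\Psi_0\|<\delta$. The operator $e^{iuL_0}Be^{-iuL_0}\in\cM'$ approximates $W(u)$ on $\Psi_0$ with the same error. Therefore
\begin{equation}
\|[Y,W(u)]\Psi_0\|\le\|[Y_1,W(u)]\|+(1+\|B\|)\,\|(Y-Y_1)\Psi_0\|+2\delta\|Y\|.
\end{equation}
We let $|u|\to\infty$, then $Y_1\to Y$, and then $\delta\to0$. This proves Eq.~\eqref{eq:abelian}.

Now let $W^\pm=e^{i\lambda q_j^\pm(u)}$. By Eqs.~\eqref{eq:YF} and~\eqref{eq:inout}, $\|W^\pm-\tau_t(W(u-t))\|\to0$ as $t\to\pm\infty$. The invariance of the Gibbs state then gives
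\begin{equation}
\|[Y(t),W^\pm]\Psi_\beta\|=\|[Y,W(u-t)]\Psi_\beta\|+o(1)\to0.
\end{equation}
Hence $[X,W^\pm]\Psi_\beta=0$. Since $\Psi_\beta$ is separating, $[X,W^\pm]=0$.

\subsection{Operators that commute with both fields}

\textbf{Step 2.} \emph{Every $X\in\cZ$ is a spin helix.}

\emph{(a) $X$ commutes with the velocity.} We fix $j$ and $\psi,\psi'\in\cD$, and write $\langle\!\langle R\rangle\!\rangle=\langle\psi',[X,R]\psi\rangle$. The functions $f_A(s)=\langle\!\langle A_j(s)\rangle\!\rangle$ and $f_U(s)=\langle\!\langle U_j(s)\rangle\!\rangle$ are bounded and continuous. Since $X$ commutes with $q_j^+(u)-q_j^-(u)$,
\begin{equation}
\int_{-\infty}^\infty ds\,\big[\dot\chi(s-u)f_A(s)+\chi(s-u)f_U(s)\big]=0\quad\text{for all }u.
\end{equation}
We convolve this equation with a smooth function $\eta$ of compact support and integrate by parts. This gives $\chi*w=0$ for the bounded function $w=\eta*(\dot f_A-f_U)$.

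Wiener's theorem (Theorem~9.3 of Ref.~\cite{Rudin}) states that if $\chi\in L^1$, $w\in L^\infty$ and $\chi*w=0$, then the Fourier transform of $w$ is supported on the zeros of the Fourier transform of $\chi$. The latter transform is $2i\im\tilde\chi(\omega)$, which vanishes only at $\omega=0$. Thus $w$ is a bounded polynomial, i.e., a constant. Since $\eta$ is arbitrary, $f_A$ is continuously differentiable and
\begin{equation}
\dot f_A(s)-f_U(s)=c,
\label{eq:const}
\end{equation}
with $c$ independent of $s$.

By Eqs.~\eqref{eq:YF} and~\eqref{eq:inout}, $\tau_t(q_j^0(u-t))-q_j^-(u)$ is the integral in Eq.~\eqref{eq:YF} with its lower limit moved to $-\infty$. Taking the commutator with $X$ and integrating by parts, we find
\begin{equation}
\big\langle\!\big\langle\tau_t\big(q_j^0(u-t)\big)\big\rangle\!\big\rangle=\chi(t-u)f_A(t)-c\int_{-\infty}^{t-u}ds\,\chi(s).
\label{eq:key}
\end{equation}
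For $u=t$, Eq.~\eqref{eq:chiprop} reduces this to
\begin{equation}
\omega_0^2\,\langle\!\langle q_j(t)\rangle\!\rangle=c.
\label{eq:qc}
\end{equation}
The derivative at $t=0$ gives $\langle\!\langle\Pi_j\rangle\!\rangle=0$. Thus $X$ commutes with $e^{ix\Pi_j}=e^{ixp_j}e^{ixA_j}$ for all real $x$ and all $j$.

\emph{(b) Spin matrices that commute with $\cZ$.} Let $\mathfrak n$ be the real vector space of constant Hermitian matrices that commute with every element of $\cZ$. By (a), $\mathfrak n$ is invariant under conjugation by $e^{ixA_k}$, and hence under $i[A_k,\cdot\,]$, for $k\ge1$. The group commutator of $e^{ix\Pi_k}$ and $e^{ix'\Pi_j}$ equals that of $e^{ixA_k}$ and $e^{ix'A_j}$. Its mixed derivative at zero shows that
\begin{equation}
i[A_k,A_j]\in\mathfrak n,\qquad j,k\ge1.
\label{eq:Fjk}
\end{equation}
Suppose that a Hermitian matrix $F$ satisfies $i[A_k,F]\in\mathfrak n$ for all $k\ge1$. Then $X$ commutes with both factors of each anticommutator in Eq.~\eqref{eq:deriv}, so that
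\begin{equation}
\frac d{dt}\langle\!\langle F(t)\rangle\!\rangle\Big|_{t=0}=\langle\!\langle i[A_0,F]\rangle\!\rangle.
\label{eq:Fdot}
\end{equation}
This applies to $F=A_j$ and to every $F\in\mathfrak n$. For $F\in\mathfrak n$ the left side vanishes, because $\cZ$ is invariant under $\tau_t$. Hence $\mathfrak n$ is also invariant under $i[A_0,\cdot\,]$.

\emph{(c) $X$ commutes with the position.} We combine Eqs.~\eqref{eq:const} and~\eqref{eq:qc} at time zero with Eq.~\eqref{eq:Fdot} for $F=A_j$. They show that $X$ commutes with
\begin{equation}
R_j=\omega_0^2q_j+U_j-i[A_0,A_j].
\end{equation}
By (a), $X$ also commutes with
\begin{equation}
e^{ix\Pi_j}R_je^{-ix\Pi_j}=\omega_0^2(q_j+x)+\frac{dV(x)}{dx},\qquad V(x)=U(\mathbf q+x\mathbf e_j)+e^{ixA_j}A_0e^{-ixA_j}.
\end{equation}
The bounded function $\langle\!\langle V(x)\rangle\!\rangle$ therefore has the constant derivative $-\omega_0^2\langle\!\langle q_j\rangle\!\rangle$, which must vanish. Thus $c=0$ and $X$ commutes with every $q_j$. It then commutes with $U_j$, and the form of $R_j$ gives $i[A_0,A_j]\in\mathfrak n$. Together with (b), this shows that $\mathfrak n$ contains all the nested commutators~\eqref{eq:s}, i.e., $\mathfrak s\subset\mathfrak n$.

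\emph{(d) $X$ acts only on the impurity.} Equation~\eqref{eq:key} with $t=0$ and $c=0$ reads $\langle\!\langle q_j^0(u)\rangle\!\rangle=-\chi(u)\langle\!\langle A_j\rangle\!\rangle$. By (a), the right side equals $\chi(u)\langle\!\langle p_j\rangle\!\rangle$. Hence $X$ commutes with the bath fields~\eqref{eq:r}. Since $\cM_B$ is a factor, $X\in\cM_S$.

Finally, $X$ commutes with $q_j$, with $\mathfrak s$, and with $\Pi_j-S_j=p_j+a_j$. Therefore $G^\dagger XG\in\cM_S$ commutes with all $q_j$, all $p_j$ and $\mathfrak s$. It is a constant matrix in $\cC$, which completes Step~2.

\subsection{The long-time limit}

The Gibbs state is invariant, so $\mathcal U_tY\Psi_\beta=Y(t)\Psi_\beta$ defines a unitary group.

\textbf{Step 3.} \emph{If $\psi$ is orthogonal to $\cZ\Psi_\beta$, then $\mathcal U_t\psi\to0$ weakly as $t\to\infty$.}

The Hilbert space is separable. Every sequence of times tending to $+\infty$ therefore has a subsequence $t_n$ along which $\mathcal U_{t_n}$ converges weakly to some operator $\Lambda$. Then $\mathcal U_{-t_n}\to\Lambda^\dagger$ weakly. The operator $\Lambda$ commutes with every $\mathcal U_t$, and hence with $\Lambda^\dagger$.

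For $Y\in\cM$, the bounded sequences $Y(\pm t_n)$ converge weakly on $\Psi_\beta$. They thus have weak limits $\Phi_\pm(Y)\in\cM$, with
\begin{equation}
\Phi_+(Y)\Psi_\beta=\Lambda Y\Psi_\beta,\qquad\Phi_-(Y)\Psi_\beta=\Lambda^\dagger Y\Psi_\beta.
\end{equation}
Since $\Lambda\Lambda^\dagger=\Lambda^\dagger\Lambda$ and $\Psi_\beta$ is separating,
\begin{equation}
\Phi_+\big(\Phi_-(Y)\big)=\Phi_-\big(\Phi_+(Y)\big).
\end{equation}
By Step~1, the left side commutes with the outgoing fields and the right side commutes with the incoming fields. This operator therefore lies in $\cZ$, and $\Lambda^\dagger\Lambda Y\Psi_\beta\in\cZ\Psi_\beta$. The vectors $Y\Psi_\beta$ are dense, so $\psi$ is orthogonal to the range of $\Lambda^\dagger\Lambda$. It follows that $\|\Lambda\psi\|^2=\langle\psi,\Lambda^\dagger\Lambda\psi\rangle=0$. This holds for every limit point $\Lambda$, which proves Step~3.

We can now prove the theorem. The form $\langle\hat D\hat C\rangle_\beta=\langle\hat D^\dagger\Psi_\beta,\hat C\Psi_\beta\rangle$ on $\cC$ is nondegenerate, because $\Psi_\beta$ is separating and $\cC$ is closed under adjoints. Hence Eq.~\eqref{eq:D} has a unique solution $D_t$, which is bounded in $t$.

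Any $Y\in\cM$ can be written as $Y=\hat C+Y_\perp$, where $C\in\cC$ and $Y_\perp\Psi_\beta$ is orthogonal to all vectors $\hat D\Psi_\beta$ with $D\in\cC$. By Steps~2 and~3, $Y_\perp(t)\to0$ weakly. Its expectation value then tends to zero in every normal state. Using Eqs.~\eqref{eq:helix} and~\eqref{eq:D}, we obtain
\begin{equation}
\langle Y(t)\rangle=\langle\hat D_t\hat C\rangle_\beta+o(1)=\langle\hat D_tY\rangle_\beta+o(1).
\label{eq:weak}
\end{equation}
This holds for all observables, including those of the bath.

To pass to the trace norm, take any sequence of times tending to infinity, and a subsequence along which $D_t$ converges to some $D$. By Eq.~\eqref{eq:weak}, $\Tr[\rho_S(t)Y]\to\Tr[\rho_\beta\hat DY]$ along this subsequence for all $Y\in\cM_S$, so $\rho_\beta\hat D$ is a density matrix. Density matrices that converge weakly to a density matrix converge in trace norm~\cite{DellAntonio}. This proves Eq.~\eqref{eq:main}.

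If the $A_\mu$ have no common nontrivial invariant subspace, Schur's lemma shows that the $a_\mu$ are multiples of the identity. Every $C\in\cC$ then commutes with all $A_\mu$ and is a multiple of the identity too, so $D_t=1$. Conversely, the projector onto a common invariant subspace is conserved, which excludes a final state independent of the initial one. This completes the proof.

\section{Technical details for the applications}
\label{app:C}

\subsection{Spin densities}

If $\mathfrak s=0$, the operator $L'$ in Eq.~\eqref{eq:gauge} describes a spinless particle and an independent spin that precesses with $a_0$. By Eq.~\eqref{eq:weak} for $N=1$, each orbital observable converges weakly to its thermal average. As above, this gives
\begin{equation}
\big\|G^\dagger\rho_S(t)G-\rho_\beta^{\rm orb}\otimes e^{-ia_0t}\rho_{\rm spin}e^{ia_0t}\big\|_1\to0,\qquad\rho_{\rm spin}=\Tr_{\rm orb}\big[G^\dagger\rho_S(0)G\big],
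\end{equation}
where $\rho_\beta^{\rm orb}$ is the mean-force state of the spinless particle. For $G=e^{-i\alpha\sigma_xy}$ and $\Sigma=\sigma_z+i\sigma_y$, we have $G\Sigma G^\dagger=\Sigma e^{2i\alpha y}$ and $e^{ih\sigma_xt}\Sigma e^{-ih\sigma_xt}=\Sigma e^{-2iht}$. Equation~\eqref{eq:profile} follows. The spin-up Gaussian packet has $\langle\Sigma e^{2i\alpha y}\rangle_0=e^{-\alpha^2l_0^2}$, which gives Eq.~\eqref{eq:domains}.

If $\mathfrak s=\mathfrak{su}(2)$, Eq.~\eqref{eq:weak} shows that the Gibbs state is the only stationary normal state. It therefore shares the symmetries of the dynamics. For $A_1=\alpha\sigma_x$, $A_0=h\sigma_y$ and even $U$, one symmetry reverses all positions and momenta and conjugates the spin by $\sigma_y$. This gives Eq.~\eqref{eq:parity}. At zero field, time reversal is a symmetry. It preserves $\mathbf q$ and reverses $\bm\sigma$, so the final spin density vanishes.

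\subsection{The spin-boson model}

We consider Eq.~\eqref{eq:sb} with $\Delta\ne0$. We assume that $J$ is continuous and positive for $\omega>0$, that $\int_0^\infty d\omega\,J\coth(\beta\omega/2)<\infty$, and that $\xi(t)=2\int_0^\infty d\omega\,J\sin\omega t$ is integrable. For $J=\lambda\omega^se^{-\omega/\Omega_c}$ we have $\xi\propto\im(\Omega_c^{-1}-it)^{-s-1}$, so these conditions hold for all $\lambda,s>0$.

We extend $J$ to an odd function and use the representation of Appendix~\ref{app:A} with $g^2=J/(1-e^{-\beta\omega})$. The field $\varphi^0(u)=\phi(e^{i\omega u}g)$ represents $\sum_nc_nx_n(u)$ and takes the place of $q_j^0(u)$. The perturbations are $Q_1=\sigma_z\varphi^0(0)$ and $Q_2=(\epsilon\sigma_z+\Delta\sigma_x)/2$. The constructions of $\tau_t$ and $\Psi_\beta$ are unchanged. The derivation of Eq.~\eqref{eq:YF} now gives
\begin{equation}
\varphi^\pm(u)=\varphi^0(u)+\int_0^{\pm\infty}ds\,\xi(s-u)\,\sigma_z(s).
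\label{eq:sbinout}
\end{equation}
Steps~1 and~3 hold with the same proofs. It remains to show that $\cZ$ contains only multiples of the identity.

For $X\in\cZ$, the convolution of $\xi$ with $\langle\!\langle\sigma_z(s)\rangle\!\rangle$ vanishes. The Fourier transform of $\xi$ is $2\pi iJ(\omega)$, so Wiener's theorem shows that $[X,\sigma_z(s)]$ does not depend on $s$. Since $\dot\sigma_z=\Delta\sigma_y$, the matrix $\sigma_y$ commutes with $\cZ$.

Let $Z\in\cM$ be the long-time average of $\sigma_z(s)$, which exists by the mean ergodic theorem for $\mathcal U_t$. The difference $P=\sigma_z-Z$ is an average of the operators $\sigma_z-\sigma_z(s)$, so it commutes with $\cZ$. The operator $Z$ is stationary, so it belongs to $\cZ$ by Step~1, and therefore commutes with $\sigma_y$. Consequently,
\begin{equation}
2\sigma_z=\sigma_z-\sigma_y\sigma_z\sigma_y=P-\sigma_yP\sigma_y
\end{equation}
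commutes with $\cZ$. Thus $\cZ$ commutes with all spin matrices and with all $\sigma_z(s)$. By Eq.~\eqref{eq:sbinout}, it commutes with all $\varphi^0(u)$ as well. It lies in the center of $\cM$, which is trivial. Step~3 now gives $\langle Y(t)\rangle\to\langle Y\rangle_\beta$ for every $Y\in\cM$ and every normal initial state.

\end{document}
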